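# Approximate rank, select and path counting below the $n\sigma$ barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S$ be a string of length $N$ over $\sigma$ symbols, generated by a grammar of size $n$. The known fast structures for rank and select on $S$ take $O(n\sigma)$ words, and reducing the factor $\sigma$ requires progress on counting paths in directed acyclic graphs (DAGs). We reduce it by any factor $\tau\ge\log N$, at the price of a relative error of $1/\tau$. Our structure takes $O(n+n\sigma/\tau)$ words and has worst-case query time $\tau^{O(\log(2+\log N/\log\tau))}$. It answers symbol-occurrence and select-next queries exactly, and all counts below $\tau$ are exact. For arbitrary DAGs with $n$ edges and $\sigma$ sinks, we count paths to sinks with the same space and accuracy in time $\tau^{O(\log\tau)}$. We also show that, for an absolute constant $\gamma>0$, $O(n^{2-\gamma})$ words suffice to count the paths between any two nodes with relative error $n^{-\gamma}$ in $O(n^{1-\gamma})$ time.

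## 1 Introduction

Genome collections, version histories and logs are often far more repetitive than their statistical entropy suggests. Grammar compression captures this by replacing a string $S$ of length $N$ with a context-free grammar of size $n$ that generates only $S$. Random access and many other queries can be answered in space close to $n$. Queries about the occurrences of a given symbol $c$ are a notable exception:

$$
\begin{aligned}
\mathsf{count}_c(S,i,j)&=\text{number of occurrences of } c \text{ in } S[i,j];\\
\mathsf{rank}_c(S,i)&=\mathsf{count}_c(S,1,i);\\
\mathsf{select}_c(S,j)&=\text{position of the } j\text{th occurrence of } c;\\
\textsf{select-next}_c(S,i)&=\text{first position after } i \text{ that holds } c.
\end{aligned}
$$

Belazzougui, Puglisi and Tabei [3] support these operations in $O(\log N)$ time and $O(n\sigma)$ words, by keeping counters for every non-terminal and every symbol. They asked whether this is optimal. They also showed that an improvement would carry over to counting paths in DAGs, where even reachability had resisted progress.

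The query time is now well understood for small alphabets [7, 14], but the factor $\sigma$ has remained. Duyster and Kociumaka [7] describe reducing it, even with slightly slower queries, as a major open question. De and Kempa [5] point out that the same difficulty arises for the *symbol-occurrence* query, which only asks whether $c$ occurs in $S[i,j]$.

The obvious way to save a factor $\tau$ in a layered grammar is to keep counters on every $\tau$th level. This costs time $2^{\tau}$. We replace the exponential dependence by a quasi-polynomial one.

**Our Contribution.** An estimate of $k$ has *relative error* $\epsilon$ if it lies in $[(1-\epsilon)k,(1+\epsilon)k]$. For $\mathsf{select}_c(S,j)$, this means returning the $j'$th occurrence for some $j'$ with $|j'-j|\le\epsilon j$. All our queries are deterministic, and their guarantees hold in the worst case. Table 1 summarizes the results for strings.

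1. In any DAG of size $n$ with $\sigma$ sinks, we count the paths from a node to a sink with relative error $1/\tau$, for $\log n\le\tau\le n$. The structure takes $O(n+n\sigma/\tau)$ words and $\tau^{O(\log\tau)}$ time, and is faster on shallow DAGs (Theorem 1).
2. In a grammar-compressed string, we support count, rank and select with the same space and error in time $\tau^{O(\log(2+\log N/\log\tau))}$. Symbol occurrence and select-next are exact (Theorem 2). In particular, linear space and $N^{o(1)}$ time are possible whenever $\sigma=N^{o(1)}$.
3. If $N=n^{O(1)}$, then for every $\delta>0$ we obtain truly subquadratic space, polynomially small error and query time $O(n^\delta)$ (Corollary 1).
4. With no bound on the height or the number of paths, we obtain truly subquadratic space, polynomially small error and truly sublinear time (Theorem 3).

We do not settle the exact version of the problem for large counts.

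**Table 1.** Rank and select in grammar-compressed strings. Here $a\ge1$ and $0<\gamma\le1/2$ are arbitrary constants.

| | Space (words) | Time | Relative error |
|---|---|---|---|
| Belazzougui et al. [3] | $O(n\sigma)$ | $O(\log N)$ | $0$ |
| Full traversal | $O(n)$ | $O(n)$ | $0$ |
| Theorem 2 | $O(n+n\sigma/\log^aN)$ | $2^{O((\log\log N)^2)}$ | $\log^{-a}N$ |
| Theorem 2 | $O(n)$ | $(\sigma+\log N)^{O(\log\log N)}$ | $1/(\sigma+\log N)$ |
| Theorem 2 | $O(n+n\sigma/N^\gamma)$ | $N^{O(\gamma\log(1/\gamma))}$ | $N^{-\gamma}$ |

**Related Work.** Pătraşcu [12] highlighted the space complexity of reachability in sparse graphs. Goldstein et al. [11] considered the hypothesis that it requires nearly quadratic space or linear time. Reachability is a special case of Theorem 3, so that hypothesis fails. The conditional lower bounds for rank in [5] concern structures built in near-linear time and do not apply to ours.

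Our main construction alternates squaring and sparsification, a pattern used for graph connectivity and Laplacian systems [13, 15]. Here the sparse matrices need to preserve only one vector, and they are never stored. We read their columns by function inversion [8], which has been used for searching and reporting in other implicit sets [2, 6]. Our bound on sampling scores follows the leave-one-out argument of Cohen et al. [4]. Section 5 uses landmark pruning in the style of Goldberg and Harrelson [10], and the thin matrix product structure of Alman and Vassilevska Williams [1].

## 2 Notation and preliminaries

We use the word RAM, with words of $\Theta(\log n)$ bits for DAGs and $\Theta(\log N)$ bits for strings. Logarithms are binary, and $n$ is assumed to exceed a suitable constant.

DAGs may have parallel edges. Replacing high-degree nodes by binary trees preserves path counts and increases the size by a constant factor. We therefore consider DAGs with $n$ nodes and out-degree at most two. The *height* is the length of a longest path.

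Fix a sink $c$. Give a path weight $1$ if it ends at $c$, and weight $\zeta=4^{-n}$ if it ends at another sink. Let $h_c(v)$ be the total weight of the paths from $v$ to sinks. For a non-sink, $h_c(v)$ is the sum of the values of its children, with multiplicity.

At most $2^n$ paths lead from $v$ to sinks. Hence $\zeta\le h_c(v)\le2^n$, and $h_c(v)$ exceeds the number of $v$-to-$c$ paths by at most $2^{-n}$. To count these paths with relative error $1/\tau$, where $1\le\tau\le n$, it is therefore enough to estimate $h_c(v)$ with relative error $1/(3\tau)$. Estimates below $1/2$ are replaced by zero.

We compute with floating-point numbers that have $O(\log n)$ bits of mantissa and exponent. These numbers are nonnegative, and we never subtract them. A sum of polynomially many products or quotients can thus be evaluated with relative error $n^{-C}$, for any constant $C$. The same holds for any value obtained by polynomially many additions.

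To *store* an index $v$ is to keep $v$ and its rounded value in a sorted array. Each stored set has its own array.

We use the following theorem. It is the trade-off $TS^3=\tilde O(U^3)$ of Fiat and Naor, with exhaustive search when $T>U$.

**Fact 1 ([8]).** *For every function $f:[U]\to[U]$ and every $\rho\ge1$, there is a structure of $O(1+U/\rho)$ words with the following property. Given $y$, it finds a preimage of $y$, or reports that there is none, using $(\rho\log U)^{O(1)}$ time and evaluations of $f$.*

Randomness is used only during construction. Each random choice succeeds with constant probability and can be checked in polynomial time, so all our structures can be built in expected polynomial time.

## 3 Path counting with a fraction of the counters

We treat each sink separately. The equations that express a node's value through its children can be substituted into themselves, which doubles the distance they span. Substitution also makes them longer, so after each round we shorten them by sampling.

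Sampling needs good upper bounds on the unknown terms. These come from nonnegativity: an equation whose value has been stored bounds every term that occurs in it.

### 3.1 Tables

Let $h$ be a positive vector indexed by $[m]$. A *table* $B$ has a row for each $v\in[m]$. The row consists of a constant $b_v\ge0$ and a list of positive entries $B_{vw}$, sorted by column $w$. Its value is
$$\mathrm{val}_B(v)=b_v+\sum_w B_{vw}h(w).$$
The *width* of $B$ is the largest number of entries in a row. We say that $B$ has *error* $\alpha$ if $e^{-\alpha}h(v)\le\mathrm{val}_B(v)\le e^{\alpha}h(v)$ for every $v$. Tables are given by deterministic procedures that compute a requested row.

Throughout this section, $K$ is an integer with $\max(6,\log m)\le K\le m$.

The *square* of $B$ has constants $b_v+\sum_wB_{vw}b_w$ and entries $\sum_wB_{vw}B_{wy}$. Before rounding, its row $v$ has value $b_v+\sum_wB_{vw}\mathrm{val}_B(w)$. If $B$ has width $t$ and error $\alpha$, the rounded square therefore has width at most $t^2$ and error $2\alpha+1/K$. One of its rows is computed from $t+1$ rows of $B$ in $t^{O(1)}$ time.

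In the next two subsections, $C$ is a table of width at most $K^{14}$ and error $\alpha\le1/2$. We reduce its width to $K^7$.

### 3.2 Reading a column

Put $r_{vw}=C_{vw}/h(v)$. Since $\mathrm{val}_C(v)\le2h(v)$,
$$\sum_w h(w)\sum_v r_{vw}\le 2m. \tag{1}$$
Choose a universal hash function $\phi:[m]\to[K^{31}]$. Call column $w$ *heavy* if at least one of the following holds:

1. $h(w)\sum_v r_{vw}>K$.
2. The column has more than $K^{15}$ entries.
3. Two rows with an entry in the column have the same value of $\phi$.

By (1), at most $2m/K$ columns satisfy the first condition. At most $m/K$ satisfy the second, because $C$ has at most $mK^{14}$ entries. Any other column satisfies the third with probability at most $K^{30}/K^{31}=1/K$. We fix $\phi$ so that $O(m/K)$ columns are heavy, and we store their indices. The other columns are *light*.

Define $f(v,i)=(w,\phi(v))$ if the $i$th entry of row $v$ lies in column $w$. Give $f$ a dummy value on all other arguments. Its domain and range fit in a universe of size $U=mK^{31}+1$, and one evaluation costs one row of $C$. We apply Fact 1 with $\rho=K^{32}$, which takes $O(m/K)$ words.

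For a light column $w$, each pair $(w,j)$ has at most one preimage. Inverting all $K^{31}$ such pairs lists the column. This takes $K^{O(1)}$ time and rows of $C$.

### 3.3 Shortening the rows

**Scores.** Put each index into a set $R$ independently with probability $1/K$, and store $R$. For a light column $w$, let
$$s(w)=\sum_{u\in R}r_{uw}.$$
We can approximate $s(w)$ by listing the column and looking up the members of $R$. For each entry in a light column, we compute a *score* $a_{vw}$ with
$$C_{vw}/s(w)\le a_{vw}\le 2C_{vw}/s(w).$$
The score is infinite if $s(w)=0$. A light column satisfies $h(w)s(w)\le K$, so
$$C_{vw}h(w)\le K a_{vw}. \tag{2}$$

We next show that the scores are small in most rows. Let
$$Q_v=\sum_{w}\min\{1,\,a_{vw}/h(v)\},$$
where the sum is over the entries of row $v$ in light columns.

Fix a light column $w$. For each row $v$ with an entry in it, set
$$X_v=\frac{r_{vw}}{r_{vw}+\sum_{u\in R\setminus\{v\}}r_{uw}}.$$
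If $v\notin R$, the column contributes at most $4X_v$ to $Q_v$. The variable $X_v$ is independent of the event $v\in R$, and $\sum_{v\in R}X_v\le1$. Therefore
$$\mathbb E\sum_{v\notin R}X_v=(K-1)\,\mathbb E\sum_{v\in R}X_v\le K.$$
Summing over columns gives $\mathbb E\sum_{v\notin R}Q_v\le4Km$. In expectation, at most $4m/K$ rows outside $R$ have $Q_v>K^2$.

**Sampling.** Consider a row $v\notin R$ with $Q_v\le K^2$. We move its terms in heavy columns into the constant, using the stored values. Among the other entries, the $K^2$ with the highest scores get probability $p_{vw}=1$. Ties are broken by column, and if there are fewer than $K^2$ entries we take them all.

This covers every entry with $a_{vw}\ge h(v)$, since each such entry contributes $1$ to $Q_v$. The sum $A_v$ of the remaining scores thus satisfies
$$A_v\le Q_v\,h(v)\le K^2h(v). \tag{3}$$

Let $\pi>\max(m,K^{14})$ be a prime with $O(\log m)$ bits. For each remaining entry, we compute a multiple $p_{vw}$ of $1/\pi$ such that
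$$\min\{1,\,K^6a_{vw}/A_v\}\le p_{vw}\le\min\{1,\,2K^6a_{vw}/A_v+1/\pi\}.$$
Note that this does not require knowing $h(v)$. By (2) and (3),
$$p_{vw}<1\quad\Longrightarrow\quad p_{vw}\ge K^3C_{vw}h(w)/h(v). \tag{4}$$

Choose $x,y\in\mathbb Z_\pi$ uniformly, once for the whole table. Keep the entry in column $w$ if $(xw+y)\bmod\pi<p_{vw}\pi$, and give it the new value $C_{vw}/p_{vw}$. Within a row, these decisions are pairwise independent and have probabilities $p_{vw}$.

The expected number of kept entries is at most $K^2+2K^6+1\le4K^6$. So more than $K^7$ are kept with probability at most $4/K$.

Before rounding, the new row has expected value $\mathrm{val}_C(v)$. By (4), its variance is at most
$$\sum_{w:\,p_{vw}<1}\frac{(C_{vw}h(w))^2}{p_{vw}}\le\frac{h(v)}{K^3}\sum_wC_{vw}h(w)\le\frac{2h(v)^2}{K^3}.$$
By Chebyshev's inequality, it deviates by more than $h(v)/K$ with probability at most $2/K$.

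**Exceptions.** Call row $v$ *exceptional* if $v\in R$, if $Q_v>K^2$, or if one of the two sampling failures occurs. The expected number of exceptional rows is at most $11m/K$. We fix $R,x,y$ so that there are at most $22m/K$, and store their indices. An exceptional row is replaced by its stored value, with no entries.

Every other row changes in value by at most $h(v)/K\le2\,\mathrm{val}_C(v)/K$. As $K\ge6$, this is a factor within $e^{\pm3/K}$. Rounding adds at most $1/K$ to the error. This proves the following.

**Lemma 1.** *Let $C$ have width at most $K^{14}$ and error $\alpha\le1/2$. With $O(m/K)$ additional words, we can define a table of width at most $K^7$ and error $\alpha+4/K$ that has entries only where $C$ does. Each of its rows is computed using $K^{O(1)}$ time and rows of $C$.*

### 3.4 Repeated squaring

A *chain of length $k$* in a table is a sequence $v_0,\dots,v_k$ in which each row $v_{i-1}$ has an entry in column $v_i$. Suppose that $B_0$ has width at most two, error $1/K$, and no chain of length $d$, where $2\le d\le K/24$.

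Let $J=\lceil\log d\rceil$ and $j_0=\lfloor\log\log K\rfloor$. For $j=1,\dots,J$, obtain $B_j$ by squaring $B_{j-1}$ and, if $j>j_0$, applying Lemma 1.

For $j\le j_0$, the width is at most $2^{2^j}\le K$. Afterwards it is at most $K^7$, so every square has width at most $K^{14}$. The errors satisfy $\alpha_j\le2\alpha_{j-1}+5/K$, which gives
$$\alpha_j\le(6\cdot2^j-5)/K\le12d/K\le1/2.$$
The same bound holds just before each application of Lemma 1, so its hypotheses are met.

An entry of $B_j$ implies a chain of length $2^j$ in $B_0$. Hence $B_J$ has no entries, and the constant in its row $v$ is an estimate of $h(v)$.

For $j\le j_0$, a row of $B_j$ needs at most $\prod_{i<j_0}(2^{2^i}+1)\le K$ rows of $B_0$, and $K^{O(1)}$ time. Each later round multiplies the cost by $K^{O(1)}$ and adds $O(m/K)$ words. The number of later rounds is $\max(0,J-j_0)=O(\log(2+d/\log K))$. We obtain the next lemma.

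**Lemma 2.** *Let $B_0$ be as above, with rows computable in $K^{O(1)}$ time. With $O(m\log d/K)$ additional words, any $h(v)$ can be estimated within a factor $e^{\pm12d/K}$ in time $K^{O(\log(2+d/\log K))}$.*

### 3.5 Counting paths

Now take a DAG of height $d\ge1$ and an integer $\tau$ with $\log n\le\tau\le n$. Fix a sink $c$ and write $h=h_c$. In both cases below, $\tau\le K\le\tau^{O(1)}$. If $K>n$, we answer a query by evaluating the whole DAG in $O(n)\le\tau^{O(1)}$ time. So assume $K\le n$.

**The case $d\le\tau$.** In $B_0$, the row of a non-sink lists its children with their multiplicities. The row of a sink is the constant $1$ or $\zeta$. This table has error zero and no chain of length $d+1$. With $K=100\tau(d+1)$, Lemma 2 uses $O(n/\tau)$ words. It gives an estimate within a factor $e^{\pm1/(8\tau)}$ in time $\tau^{O(\log(2+d/\log\tau))}$.

**The case $d>\tau$.** We first cut long paths with a random set of nodes, as in [17]. Put each node in $Z$ independently with probability $1/\tau$, and let $L=\lceil\tau\ln(10\tau^2)\rceil$. Call a path to a sink *long* if it begins with $L+1$ nodes that are neither sinks nor in $Z$.

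A fixed path is long with probability at most $e^{-L/\tau}\le1/(10\tau^2)$. By Markov's inequality, the long paths from $v$ have total weight above $h(v)/(10\tau)$ with probability at most $1/\tau$. We add all such nodes $v$ to $Z$, which creates no new long paths. We can thus fix and store a set $Z$ of $O(n/\tau)$ nodes such that, for every $v$, the long paths from $v$ weigh at most $h(v)/(10\tau)$.

Define a positive vector on the $m=n(L+1)$ pairs $(v,i)$ with $0\le i\le L$:
$$
h'(v,i)=\begin{cases}
h(v)&\text{if } v \text{ is a sink or } v\in Z,\\
\zeta&\text{otherwise, if } i=0,\\
\sum_{v\to w}h'(w,i-1)&\text{otherwise.}
\end{cases}
$$
Since $h\ge\zeta$ everywhere, $h(v)-h'(v,L)$ lies between zero and the weight of the long paths from $v$.

These equations form a table of width at most two, with error $1/K$ from rounding and no chain of length $L+1$. Its rows are computed from the DAG and $Z$. With $K=100\tau(L+1)^2$, Lemma 2 uses $O(n/\tau)$ words and $\tau^{O(\log\tau)}$ time. Its estimate of $h'(v,L)$ is an estimate of $h(v)$ with relative error at most $1/(10\tau)+1/(7\tau)<1/(3\tau)$.

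We keep one copy of the DAG and one such structure per sink. This gives our main theorem.

**Theorem 1.** *Consider a DAG with $n$ nodes, out-degree at most two, $\sigma$ sinks and height $d$, and let $\log n\le\tau\le n$. There is a structure of $O(n+n\sigma/\tau)$ words that returns the number of paths from any node to any sink, with relative error $1/\tau$, in time*
$$\tau^{O(\log(2+\min(d,\tau)/\log\tau))}.$$

## 4 Rank and select in less space

**Theorem 2.** *Let a grammar of size $n$ generate a string $S$ of length $N$ over $\sigma$ symbols, and let $\tau\ge\log N$. There is a structure of $O(n+n\sigma/\tau)$ words that supports count, rank and select with relative error $1/\tau$, and symbol occurrence and select-next exactly. Each query takes time*
$$\tau^{O(\log(2+\log N/\log\tau))}.$$
*Counts and ranks smaller than $\tau$ are exact, as is $\mathsf{select}_c(S,j)$ for $j<\tau$.*

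Ganardi, Jeż and Lohrey [9] show that $S$ has a grammar of size $O(n)$ and height $O(\log N)$, with right-hand sides of length at most two. We keep this grammar and the expansion length of each non-terminal. In its DAG, the number of paths from a non-terminal $X$ to $c$ is the number of occurrences of $c$ in the expansion of $X$.

We apply Theorem 1 with a sufficiently large constant multiple of $\tau$. If this parameter exceeds the number of nodes, we evaluate the DAG exactly at query time instead. We round every estimate to the nearest integer. This at most doubles its error, so we may assume relative error $\epsilon=1/(2\tau)$.

A range $S[i,j]$ is the concatenation of the expansions of $O(\log N)$ grammar symbols, found by descending towards $i$ and $j$. Adding their estimates answers count and rank with relative error $\epsilon$. The result is zero exactly when $c$ does not occur in the range. Binary search with this test finds the next or previous occurrence of $c$ exactly.

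For $\mathsf{select}_c(S,j)$, assume that $c$ occurs at least $j$ times. Write $\tilde r(i)$ for the estimated rank, with $\tilde r(0)=0$. If $\tilde r(N)<j$, let $p=N$. Otherwise, binary search finds a position $p$ with $\tilde r(p-1)<j\le\tilde r(p)$. This does not require $\tilde r$ to be monotone. In both cases, $j'=\mathsf{rank}_c(S,p)$ satisfies
$$\frac{j}{1+\epsilon}\le j'\le1+\frac{j-1}{1-\epsilon},$$
so $|j'-j|\le j/\tau$. We return the last occurrence of $c$ in $S[1,p]$, which is the $j'$th.

Each operation makes $O(\log^2N)\le\tau^{O(1)}$ path-counting queries. The exactness claims follow because two integers that differ by less than one are equal. This completes the proof.

**Corollary 1.** *For all constants $a,\delta>0$ there is a $\gamma>0$ with the following property. If $N\le n^a$, the operations of Theorem 2 can be supported in $O(n+n^{1-\gamma}\sigma)$ words and $O(n^\delta)$ time, with relative error $n^{-\gamma}$. The same bounds hold for counting node-to-sink paths in a DAG of size $n$ with at most $n^a$ source-to-sink paths.*

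To see this, take $\tau=n^\gamma$. The time is $n^{O(\gamma\log(2+a/\gamma))}$, and the exponent tends to zero with $\gamma$. For a DAG we follow the reduction in [3]. Join the sources under a new root and read the result as a grammar. A path count is then a count query on one occurrence of the node's expansion.

## 5 Subquadratic space for arbitrary DAGs

On a deep DAG with very many paths, Theorem 1 gives no useful time bound once $\tau$ is polynomial in $n$. For this case we use a pruned search. Its pruning test is an entry of a thin $(\max,+)$ product, so we begin with such products.

### 5.1 Thin products

The next construction is that of Alman and Vassilevska Williams [1]. We include it because we need different parameters: a larger saving in space, for a thinner product. Let $X$ and $Y$ be 0/1 matrices of dimensions $n\times D$ and $D\times n$, where $D=4^k$.

Take *outer* variables $x_i,y_j$ for $i,j\in[3]$, and *inner* variables $p_{ij},q_{ij}$ for $i,j\in[2]$. Extend $p$ to a $3\times3$ array with zero third column and zero column sums. Extend $q$ to one with zero third row and zero row sums. Schönhage's identity [16] is
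$$\sum_{i,j\in[3]}(x_i+p_{ij})(y_j+q_{ij})-\Big(\sum_ix_i\Big)\Big(\sum_jy_j\Big)=\sum_{i,j\in[2]}p_{ij}q_{ij}. \tag{5}$$
Name the ten products on the left by $\Lambda=[3]^2\cup\{0\}$, where $0$ names the last product with its sign.

Let $\ell$ be a large constant multiple of $k$. Consider two arrays, one indexed by length-$\ell$ strings of the seven $x,p$ variables and the other by such strings of the seven $y,q$ variables. Both are zero outside the strings with exactly $k$ inner variables.

For each $k$-set $Q\subseteq[\ell]$, the strings with inner positions $Q$ form a $3^{\ell-k}\times D$ matrix $X_Q$ in the first array. In the second, they form a $D\times3^{\ell-k}$ matrix $Y_Q$. Each $\lambda\in\Lambda^\ell$ defines a linear form in each array, by taking tensor products of the corresponding factors in (5). Let $\Pi(\lambda)$ be the product of the two forms.

Fix symbols from $[3]^2$ outside $Q$, and sum $\Pi(\lambda)$ over all choices inside $Q$. By (5), every surviving term uses matching inner variables throughout $Q$. It must therefore use outer variables elsewhere. The sum is the entry of $X_QY_Q$ specified by the fixed symbols.

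Put $t=\lceil k/100\rceil$. We evaluate directly the terms with fewer than $t$ nonzero symbols in $Q$. We group the others by their prefix within $Q$, up to the $t$th nonzero symbol, and write $*$ at the remaining positions of $Q$. A query then adds at most
$$\sum_{s\le t}\binom ks9^s\le(900e)^t=O(2^{0.12k})$$
terms and group sums.

A group is described by a string with exactly $k-t$ symbols from $\{0,*\}$, with every $0$ before every $*$. Its sum does not otherwise depend on $Q$. We precompute all group sums, of which there are at most $(k+1)\binom{\ell}{k-t}9^{\ell-k+t}$.

Let $g=\lfloor\binom{\ell}{k}^{1/2}\rfloor$. Divide the rows of $X$ into bands, each made of $g$ blocks of $3^{\ell-k}$ rows, padding with zeros. Divide the columns of $Y$ likewise. Assign a different set $Q$ to each $(a,b)\in[g]^2$. For a pair of bands, let $X_Q$ be the $a$th row block and $Y_Q$ the $b$th column block. Unassigned sets get zero matrices.

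The linear forms depend on one band each, so all their values fit in $O(n10^\ell)$ words. The number of group sums per entry of $XY$ is at most
$$4(k+1)\left(\frac{9k}{\ell-k}\right)^t.$$
This is $O(1/D)$ when the constant $\ell/k$ is large enough. If $10^\ell\le\sqrt n$, we obtain the following.

**Lemma 3 (after [1]).** *There is a constant $c_0\ge1$ such that, if $D^{c_0}\le n$, a structure of $O(n^2/D)$ words returns any entry of $XY$ in $O(D^{1/8})$ time.*

Now let $A$ and $B$ be $n\times P$ and $P\times n$ integer matrices with polynomially bounded entries. Assume that $P$ is a power of two and $P^{4c_0}\le n$. We want $\max_p(A_{cp}+B_{pw})$. Make the $P$ sums distinct by scaling both matrices by $P$ and adding $p$ to $A_{cp}$. Then permute the inner indices at random.

By Fredman's trick, index $p'$ beats index $p$ exactly when
$$A_{cp'}-A_{cp}>B_{pw}-B_{p'w}.$$
For each pair $p\ne p'$, sort these $2n$ differences and cut them into $P^3$ blocks of size $O(n/P^3)$. Only $O(n^2/P)$ pairs $(c,w)$ ever share a block. We keep their answers explicitly.

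For every other pair, the block numbers decide all comparisons. The number of indices $p'\le i$ that beat $p$ is then an inner product of 0/1 vectors of length $P^4$. Their coordinates are pairs $(p',\beta)$, and only those with $p'\le i$ and $p'\ne p$ are used. The vector of $c$ marks its own block $\beta$, and the vector of $w$ marks all blocks above its own. Applying Lemma 3 for every $p$ and $i$ takes $O(n^2/P^2)$ words in total.

Binary search on $i$ now finds the first index that beats $p$. Starting at the first index, we follow the left-to-right maxima. In a random order, their number $r$ satisfies $\mathbb E\,2^r=\prod_{i\le P}(1+1/i)=P+1$. So, in expectation, $O(n^2/P)$ pairs have $r>2\log P$. We keep their answers as well.

**Lemma 4.** *Under these assumptions, a structure of $O(n^2/P)$ words returns any entry of the $(\max,+)$ product of $A$ and $B$ in $O(\sqrt P\log^2n)$ time.*

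### 5.2 A pruned search

Let $K$ be the largest power of two with $K^{16c_0}\le n$, and let $P=K^4$. We make three independent random choices, shared by all sinks. The sets $Z$ and $W$ each contain every node independently with probability $1/K$. The sequence $R$ consists of $P$ independent uniform nodes.

Let $G(v,w)$ count the paths from $v$ to $w$ that avoid $Z$, except possibly at their last node. Define
$$\mu_c(w)=\max_{p\in R}\frac{G(p,w)}{h_c(p)},\qquad T_c(v)=\Big\{w:\frac{G(v,w)}{h_c(v)}>\mu_c(w)\Big\}.$$
Apply Lemma 4 to the integers $\lceil\log(1/h_c(p))\rceil$ and $\lceil\log G(p,w)\rceil$, with a sufficiently negative integer standing for $\log 0$. This gives access to values $\tilde\mu_c(w)$ with $\mu_c(w)\le\tilde\mu_c(w)\le4\mu_c(w)$.

From now on we fix a sink $c$ and drop the subscript. Draw a path from $p$ to a sink with probability proportional to its weight. The sum $\sum_wG(p,w)h(w)/h(p)$ is the expected number of nodes visited until the path meets $Z$ or ends. Averaged over $Z$, this is at most $K$. Hence $\mathbb E\sum_w\mu(w)h(w)\le PK$. Call $w$ *large* if $\mu(w)h(w)>K^{-4}$. The expected number of large nodes is at most $K^9\le n/K$.

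For a uniform node $v$, the event $w\in T(v)$ says that $v$ gives the strict maximum among $P+1$ independent samples. This has probability at most $1/(P+1)$. In expectation, therefore, at most $n/K$ nodes $v$ have $|T(v)|>nK/P$.

We store these nodes, the large nodes, $Z$ and $W$. It remains to answer a query at a node $v$ with $|T(v)|\le nK/P$.

A *search with threshold $H$* starts with flow $F(v)=1$. It processes the nodes that receive flow in topological order, using a priority queue. At node $w$ it does the following:

1. If $w$ is a sink, is large, or lies in $Z$, then $w$ is a *known end*.
2. Otherwise, if the computed flow is at most $2H\tilde\mu(w)$, then $w$ is an *unknown end*.
3. Otherwise, $w$ is *expanded*: its flow is added along each outgoing edge.

The search aborts if it would make more than $nK/P$ expansions. Let $F$ denote the exact flows. The computed ones are well within a factor two of them. If the search finishes, then
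$$h(v)=\sum_{\text{ends }w}F(w)h(w). \tag{6}$$

We always have $F(w)\le G(v,w)$. If $H\ge h(v)$, every expanded node therefore belongs to $T(v)$, and the search finishes. Binary search over the powers of two in $[\zeta,2^n]$ finds, with $O(\log n)$ searches, a threshold $H$ at which the search finishes and for which either $H=\zeta$ or the search with $H/2$ aborts. In both cases $H\le2h(v)$. Every unknown end then satisfies
$$F(w)h(w)\le16H\mu(w)h(w)\le32h(v)/K^4. \tag{7}$$

We estimate (6) by adding the terms of the known ends and $K$ times the terms of the unknown ends in $W$. The search does not depend on $W$, so before rounding this estimate is unbiased. By (6) and (7), its variance is at most $32h(v)^2/K^3$. It is therefore wrong by more than $h(v)/K$ with probability at most $32/K$. We store the nodes $v$ for which this happens, and consult that list only at the start of a query.

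Summed over all sinks, the expected space is $O(n^2/K)$, and we fix random choices that attain this bound. Every query has relative error $O(1/K)$ and takes time
$$O\big(\log n\cdot(nK/P)\cdot\sqrt P\log^2n\big)=O\big((n/K)\log^3n\big).$$
Attaching a new sink to every node lets us count paths between arbitrary nodes. Since $K=n^{\Omega(1)}$, we have proved the following.

**Theorem 3.** *There is an absolute constant $\gamma>0$ such that every DAG with $n$ nodes and edges has a structure of $O(n^{2-\gamma})$ words that returns the number of paths between any two nodes, with relative error $n^{-\gamma}$, in $O(n^{1-\gamma})$ time.*

## 6 Concluding Remarks

A counter for every non-terminal and symbol is unnecessary for locating a symbol or for counting it to high relative accuracy. Any polylogarithmic factor of the space can be saved with quasi-polylogarithmic query time. When $N=n^{O(1)}$, a polynomial factor can be saved with query time $n^\delta$. The constants in our exponents are large, and the structures are not intended to be practical.

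Exact rank and select for large counts remain open. Our bounds on unknown terms depend on nonnegativity, and they say nothing about the low-order bits of a large count.

It is also open whether the time in Theorem 1 can be made polynomial in $\tau$. The loss comes from nesting function inversion once per round of squaring. Removing it would give polylogarithmic time for every polylogarithmic saving, and would extend Corollary 1 to all DAGs.
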